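# Note on lower bounds for the joint local laws of the number of prime factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider any number of linear polynomials $Q_1,\dots,Q_r$. By results of Goudout and Tenenbaum, the joint law of the numbers of distinct prime factors of the $Q_j(n)$, $n\le x$, is at most a constant times a product of Poisson laws. We prove a converse inequality for arbitrary sets of sufficiently large values and all large $x$. In the central range, it shows that their bound has the right order of magnitude for most vectors, and is sharp to within a factor $(\log\log x)^{o(1)}$ for every vector.

Write $\omega(n)$ for the number of distinct primes dividing $n$, and $\log_k$ for the $k$-fold iterated logarithm. Fix $r\ge2$ distinct polynomials $Q_j(X)=a_jX+b_j\in\mathbb Z[X]$ with $a_j\ge1$ and $(a_j,b_j)=1$. For a set $\mathcal K$ of $r$-tuples of positive integers, let $N(x;\mathcal K)$ count the $n\le x$ for which all $Q_j(n)$ are positive and
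$$\big(\omega(Q_1(n)),\dots,\omega(Q_r(n))\big)\in\mathcal K .$$
Put
$$\lambda:=\log_2x,\qquad \pi(k):=\frac{\lambda^{k-1}}{(k-1)!\,\log x}\quad(k\ge1),$$
and let $\Pi$ denote the product of the appropriate number of copies of the probability law $\pi$. Goudout [7] for $r=2$, and Tenenbaum [18] for all $r$, proved that for each fixed $R>0$
$$N(x;\mathcal K)\ll x\,\Pi(\mathcal K)\qquad\big(\mathcal K\subset[1,R\lambda]^r\big).\tag1$$
The theorem of [18] also covers polynomials of higher degree and short intervals.

To decide whether (1) is sharp, one has to get round the parity obstruction: the sieve locates each $\omega(Q_j(n))$ only to within a bounded error, as in [3].

For $r=2$, infinitude results were obtained in [13] and [5], following Heath-Brown's work on the divisor function [8]. Tao and Teräväinen [17] recently found the asymptotic number of solutions of $\omega(n)=\omega(n+1)$, and Andreevski [1] proved a two-dimensional local limit theorem. Both results hold for $x$ in a set of logarithmic density one. They rest on estimates for binary correlations of multiplicative functions, on which see also [12] and [19].

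The published results for $r\ge3$ are much weaker. It is shown in [16] that the 27 patterns of $(\omega(n+1),\omega(n+2),\omega(n+3))$ modulo 3 have positive lower density. In [6], triples of integers with the same factorization type are found at bounded, but unspecified, distances.

We prove the following converse of (1), for every $r$.

**Theorem 1.** *Let $R\ge2$. There is a constant $C=C(r,R)$ with the following property. Uniformly for $x\ge x_0$ and all non-empty sets $\mathcal K\subset[k_0,R\log_2x]^r$ of integer vectors, we have*
$$N(x;\mathcal K)\gg x\,\Pi(\mathcal K)\exp\Big\{-C\sqrt{\Lambda\log\Lambda}-C\,\frac{\Lambda\log\Lambda}{\log_3x}\Big\},\qquad \Lambda:=\log\frac3{\Pi(\mathcal K)}.\tag2$$
*Here $x_0$, $k_0$ and the implied constant depend only on $R$ and the $Q_j$.*

Let $\varrho(\mathbf k):=N(x;\{\mathbf k\})/(x\Pi(\mathbf k))$ be the ratio of the true local law to the independent model.

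**Corollary 2.** *Fix $A>0$, and let $\mathcal B$ be the set of $\mathbf k$ with $|k_j-\lambda|\le A\sqrt{\lambda\log\lambda}$ for all $j$. For large $x$ and a suitable $C'=C'(r,A)$, we have*
$$\mathrm e^{-C'\sqrt{\log_3x\,\log_4x}}\ll\varrho(\mathbf k)\ll1\qquad(\mathbf k\in\mathcal B).\tag3$$
*Moreover, for each fixed $\tau>0$,*
$$\Pi\{\mathbf k\in\mathcal B:\ \varrho(\mathbf k)\le\delta\}\ll\delta^{\tau}\qquad(0<\delta\le1).\tag4$$

Indeed, every non-empty $\mathcal K\subset\mathcal B$ has $\Lambda\ll\log\lambda$, so the expression in braces in (2) is $O(\sqrt{\Lambda\log\Lambda})$. Together with (1), this gives (3). It also gives $N(x;\mathcal K)\gg x\Pi(\mathcal K)^{1+1/\tau}$. The set $\mathcal K$ appearing in (4) satisfies $N(x;\mathcal K)\le\delta x\Pi(\mathcal K)$, and (4) follows.

*Remarks.* (i) By (1) and (4), all moments of $\varrho$ on $\mathcal B$, of positive or negative order, are bounded independently of $x$.

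(ii) Applying (1) and (2) to the diagonal, and the Hardy–Ramanujan inequality to values exceeding $2\lambda$, we obtain
$$\frac{x\,\mathrm e^{-C'\sqrt{\log_3x\log_4x}}}{(\log_2x)^{(r-1)/2}}\ll\#\{n\le x:\omega(n+1)=\dots=\omega(n+r)\}\ll\frac x{(\log_2x)^{(r-1)/2}} .$$
The same holds with any fixed differences between the values. Also by (2), every pattern of $(\omega(Q_j(n)))_j$ to every modulus has positive lower density, and each fixed $\mathbf k$ with $\min k_j\ge k_0$ occurs at least $x/(\log x)^{O(1)}$ times.

(iii) The theorem falls short of a complete converse. We do not remove the exponential factor in (3). When $|k_j-\lambda|\asymp\lambda$ for some $j$, we lose a power of $\log x$. We treat neither short intervals nor non-linear $Q_j$, and it is essential to the proof that prime factors are counted without multiplicity.

(iv) The proof has two main steps. Lemma 2 constructs a finite system of linear forms such that approximate values of $\omega$ on the whole system force one exact solution. It plays the part of the special sets of [8] and [9]. On its own, it yields only a large power of $\Pi(\mathcal K)$.

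Lemma 4 then replaces the integers by a model in which this loss nearly disappears. Its arithmetic input is a version of the *upper* bound (1) that is uniform in the number of shifts. Transference of this kind is familiar for sparse random sets [2]. Our argument conditions on a small random sample, an idea found in Montanari [11] and used for hypergraphs by Kozma and Samotij [10]. The use of dilations goes back to Tao [15]. Dilating by integers with unusually many small prime factors is an idea from OpenAI's weighted dilation graphs, as described in [19, §1.2.2].

*Proof of Theorem 1.* Let $\omega(n,P)$ be the number of prime factors of $n$ exceeding $P$, and let $P^+(n)$ be the largest prime factor of $n$. We write $\mathsf D(\cdot\|\cdot)$ for relative entropy and $\|\cdot\|$ for the $\ell^1$ norm of a measure. We put $\sigma:=\Pi(\mathcal K)$.

We use the fundamental lemma of the sieve [4, Lemma 6.8]. In dimension $\kappa$, with constant $K$ and level $z^u$, $u\ge9\kappa+1$, its main terms have relative error at most $\mathrm e^{9\kappa-u}K^{10}$. If $s$ classes are removed modulo primes $p>2s$, we may take $\kappa=2s$ and $K=\mathrm e^{O(s)}$, and the remainder attached to a modulus $d$ is at most $d$. Hence the following holds with an absolute constant $c_0$.

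(S) *Let $\mathcal P$ be a set of primes in $(2s,z]$, and choose $s$ distinct classes modulo each of them. In any interval of length $Z\ge z^{c_0s}$, the number of integers avoiding all these classes lies between $\frac12$ and $2$ times $Z\prod_{p\in\mathcal P}(1-s/p)$.*

The first lemma is a sieve lower bound of classical type. What matters is that the width $B$ of the window grows only logarithmically with the number of forms.

**Lemma 1.** *Let $s\ge2$ and $B=B(s,R):=\lceil c_1\log(sR)\rceil$, with $c_1$ a suitable absolute constant. Let $f_1,\dots,f_s\in\mathbb Z[X]$ be linear and pairwise non-proportional, with positive leading coefficients. There is a constant $P_0$ such that the following holds for large $X$. Suppose*
$$P_0\le P\le\log X,\qquad q\le X^{1/4},\qquad P^+(q)\le P,\qquad 0\le k_i\le2R\log_2X .$$
*Then the number of $T\in(X,2X]$ in any given class modulo $q$ satisfying $k_i\le\omega(f_i(T),P)\le k_i+B$ for all $i$ is*
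$$\gg\frac X{q(\log P)^{3Rs}}\prod_{i\le s}\frac{(\log_2X)^{k_i}}{k_i!\,\log X}.$$

*Proof.* Take $P_0>2s$ so large that the $f_i$ have $s$ distinct roots modulo each $p>P_0$. Put
$$\delta:=\frac1{\max(48,4c_0)\,sR},\qquad z:=X^\delta,\qquad \ell:=\sum_{P<p\le z}\frac1p=\log_2X-\log_2P+O(1).$$
Draw $k_1+\dots+k_s$ independent primes from $(P,z]$, with probabilities $1/(p\ell)$. If $P_0$ is large, two of them coincide with probability at most $1/4$. The logarithm of their product has mean at most $3Rs\delta\log X\le\frac1{16}\log X$. So, with probability at least $1/2$, they are distinct and their product is at most $X^{1/4}$. Therefore
$$\sum_{g_1,\dots,g_s}\frac1{g_1\cdots g_s}\ge\frac12\prod_i\frac{\ell^{k_i}}{k_i!}\gg(\log P)^{-3Rs}\prod_i\frac{(\log_2X)^{k_i}}{k_i!}.\tag5$$
Here the sum is over tuples with $\omega(g_i)=k_i$ whose product $g$ is squarefree, at most $X^{1/4}$, and composed of primes of $(P,z]$.

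Fix such a tuple. Consider the $T\in(X,2X]$ in the given class such that, for each $i$, the primes of $(P,z]$ dividing $f_i(T)$ are exactly those dividing $g_i$. By (S), there are at least $Z/2$ of them, where
$$Z:=\frac X{qg}\prod_{P<p\le z,\ p\nmid g}\Big(1-\frac sp\Big)\gg\frac X{qg(\log X)^s}.$$
If $h\le X^{1/4}$ has no prime factor $\le z$, then (S) also shows that at most $2Z/h$ of them satisfy $h\mid f_i(T)$.

Put $\eta:=1+\log(1/\delta)$, so that $\sum_{z<p\le X}1/p\le\eta$, and let $b:=\lceil \mathrm e^2\eta\rceil$. The number of our $T$ for which some $f_i(T)$ has at least $b$ prime factors in $(z,X^{1/(4b)}]$ is at most
$$2sZ\eta^b/b!\le2s\,\mathrm e^{-b}Z\le Z/4 .$$
No $f_i(T)$ has more than $5b$ prime factors exceeding $X^{1/(4b)}$. Thus at least $Z/4$ values of $T$ satisfy the required inequalities, provided $B\ge6b$. Different tuples give different $T$, so (5) completes the proof. □

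Given $m\ge r$, let $U:=\{1,\dots,m\}^r$. Let $V_j$ be the set of lines of this grid parallel to the $j$-th axis, and put $V:=V_1\cup\dots\cup V_r$. For $u\in U$, write $u(j)$ for the line of $V_j$ through $u$. From now on,
$$s:=|V|=rm^{r-1},\qquad B:=B(s,R).$$

**Lemma 2.** *For a suitable $m=m(r,R)$, there exist an arithmetic progression $\mathcal T$, distinct integers $\beta_v\ge0$ and integers $\gamma_v$ $(v\in V)$, and non-constant affine functions $n_u$ and integers $\varepsilon_j(u)\in[0,B]$ $(u\in U,\ j\le r)$, with the following properties.*

(a) *For all large $T\in\mathcal T$, each $n_u(T)$ is an integer in $[1,T]$, and*
$$\omega(T+\beta_{u(j)})-\gamma_{u(j)}=\omega\big(Q_j(n_u(T))\big)+\varepsilon_j(u)\qquad(1\le j\le r).$$

(b) *For every $\mathbf c\in\{0,\dots,B\}^V$, there is a $u\in U$ with $c_{u(j)}=\varepsilon_j(u)$ for all $j$.*

*Proof.* Choose the $\varepsilon_j(u)$ independently and uniformly in $\{0,\dots,B\}$. The probability that (b) fails is at most
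$$(B+1)^{rm^{r-1}}\exp\{-m^r/(B+1)^r\}.$$
Since $B\ll_{r,R}\log m$, this is less than 1 for large $m$. We fix $m$ and a choice satisfying (b).

Put $a:=a_1\cdots a_r$ and $h_j:=ab_j/a_j$. The $h_j$ are distinct integers, and $an+h_j=(a/a_j)Q_j(n)$. For a large integer $K$, set
$$\varphi(u):=\sum_iu_iK^i,\qquad\chi(u):=\sum_iu_iK^ih_i .$$
The $\varphi(u)$ are distinct and positive. Let $L_0:=a^2\cdot H_0!$, where $H_0$ exceeds $r$, all $\varphi(u)$ and all $|h_i-h_j|$. For a positive multiple $L$ of $L_0$, define
$$d_u:=1+L\varphi(u),\qquad n_u(T):=\frac{T-L\chi(u)}{a\,d_u}.$$
Then
$$d_u\big(an_u(T)+h_j\big)=T+\beta_{u(j)},\qquad\beta_{u(j)}:=h_j+L\sum_{i\ne j}u_iK^i(h_j-h_i).\tag6$$
This number does not involve $u_j$, so it depends only on the line $u(j)$. The $\beta_v$ are distinct: for lines of different directions this is seen modulo $L$, and for parallel lines it holds because $K$ is large.

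All prime factors of the $d_u$ exceed $H_0$. A prime dividing both $d_u$ and $d_{u'}$ would divide $\varphi(u)-\varphi(u')$. Hence the $d_u$ are pairwise coprime.

Let $B_1:=B(m^r,R)\ge B$ and $\gamma:=2rB_1$. We claim that $L=L_0t$ can be chosen so that
$$\gamma\le\omega(d_u)\le\gamma+B_1\qquad(u\in U).$$
Take a large constant $P$. Allot to each $u$ its own set of $\gamma$ primes $p\le P$ not dividing $L_0$, and require that they divide $1+L_0\varphi(u)t$. Require that every other prime $p\le P$ divide $t$. These conditions define a class modulo $\prod_{p\le P}p$, on which each $d_u$ has exactly $\gamma$ prime factors $\le P$. The claim follows from Lemma 1, applied to the $m^r$ forms $1+L_0\varphi(u)t$ with all $k_i=0$.

For each $u$, we may now choose $r$ disjoint sets of prime factors of $d_u$, the $j$-th of cardinality
$$\omega(d_u)-\gamma+B_1-\varepsilon_j(u)\in[0,2B_1].$$
For $p\mid d_u$, we have $p>r$ and the $h_j$ are distinct modulo $p$. So there is an integer $N_u$ such that a prime $p\mid d_u$ divides $N_u+h_j$ exactly when it lies in the $j$-th set. Define $\mathcal T$ by
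$$T\equiv0\pmod{a^2},\qquad T\equiv L\chi(u)+d_uN_u\pmod{d_u^2}\quad(u\in U).$$
For $T\in\mathcal T$, the number $n=n_u(T)$ is an integer divisible by $a$, and $an\equiv N_u\pmod{d_u}$. By (6),
$$\omega(T+\beta_{u(j)})=\omega(an+h_j)+\gamma-B_1+\varepsilon_j(u).$$
Since $Q_j(n)\equiv b_j\pmod a$, the difference $\omega(an+h_j)-\omega(Q_j(n))$ depends only on $j$. This proves (a). A translation of $T$ makes the $\beta_v$ non-negative. □

We next spread the set $\mathcal K$ over the grid. The device of conditionally independent copies is borrowed from the entropy approach to Sidorenko's inequality [14]. Put $C_0:=2m^{r(r-1)}$.

**Lemma 3.** *There is a measure $\mu$ on vectors $\boldsymbol\kappa=(\kappa_v)_{v\in V}$ of positive integers, of mass at least $1/2$, such that $\mu\le \mathrm e^{C_0\Lambda}\Pi$ and, for every $u\in U$, the image of $\mu$ under $\boldsymbol\kappa\mapsto(\kappa_{u(j)})_j$ is at most $\sigma^{-1}\mathbf 1_{\mathcal K}\Pi$.*

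*Proof.* Start from a random vector $(k_1,\dots,k_r)$ with law $\sigma^{-1}\mathbf 1_{\mathcal K}\Pi$. For $j=1,\dots,r$ in turn, replace $k_j$ by copies $\kappa_v$ $(v\in V_j)$ that are conditionally independent given all the other current coordinates. At the end, each $(\kappa_{u(j)})_j$ has the initial law.

Before step $j$, the chain rule writes the entropy relative to $\Pi$ as $D'+D''$. Here $D'\ge0$ comes from the other coordinates, and $D''\ge0$ from $k_j$ given these. After the step, it equals $D'+|V_j|D''$. The final relative entropy $D$ is therefore at most $\frac12C_0\log(1/\sigma)$.

Let $\phi$ be the density of the final law with respect to $\Pi$. Under this law, $\max(0,\log\phi)$ has mean at most $D+1$. Hence $\log\phi\le2D+2\le C_0\Lambda$ with probability at least $1/2$. We take for $\mu$ the restriction of the law to this event. □

These lemmas already give
$$N(x;\mathcal K)\gg x\,\sigma^{C_0+1}.\tag7$$

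To see this, fix $P_1$ exceeding the modulus of $\mathcal T$ and the constant $P_0$ attached to the forms $T+\beta_v$. Replace $\mathcal T$ by a subprogression whose modulus $q_1$ has as prime factors exactly the primes $\le P_1$. Then
$$\vartheta_v:=\omega(T+\beta_v)-\omega(T+\beta_v,P_1)$$
is constant on $\mathcal T$. We set $k_0:=1+\max_v\vartheta_v$.

If $\sigma\ge \mathrm e^{-\lambda/10}$, we first discard the vectors of $\mathcal K$ having a coordinate below $\lambda/2$. Their measure is $O(\mathrm e^{-\lambda/7})$, so this divides $\sigma$ by at most 2. For $\boldsymbol\kappa$ in the support of $\mu$, the shift $\kappa_v\mapsto\kappa_v+\gamma_v-\vartheta_v$ then multiplies $\Pi(\boldsymbol\kappa)$ by a factor $\gg1$. If $\sigma<\mathrm e^{-\lambda/10}$, this factor is at least $\lambda^{-O(1)}\gg\sigma$.

In both cases, Lemma 1 provides $\gg x\sigma\Pi(\boldsymbol\kappa)$ integers $T\in\mathcal T\cap(x/2,x]$ with
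$$c_v:=\omega(T+\beta_v)-\gamma_v-\kappa_v\in[0,B]\qquad(v\in V).$$
For each of them, Lemma 2 gives a $u$ with $\omega(Q_j(n_u(T)))=\kappa_{u(j)}$ for all $j$. Thus $n_u(T)$ is counted by $N(x;\mathcal K)$. A given $n$ arises from $O(1)$ pairs $(T,\boldsymbol\kappa)$, and the support of $\mu$ has $\Pi$-measure $\gg\sigma^{C_0}$. This proves (7).

To bring the exponent in (7) down towards 1, we need the following model.

**Lemma 4.** *Let $\varpi$ be a positive probability on a finite set $\mathcal A$, and let $M\ge2$, $\Delta\ge1$. Let $(W_y)_{y\in Y}$ be a finite family of $\mathcal A$-valued random variables such that*
$$\mathbb P(W_y=k_y\text{ for all }y\in S)\le M^{|S|}\prod_{y\in S}\varpi(k_y)\qquad(S\subset Y,\ k_y\in\mathcal A).\tag8$$
*Let $\mathcal F$ be a set of injections $f:V\to Y$. Suppose that two distinct members of $\mathcal F$ agree at no more than one point, and that for any $v,y$ at most $\Delta$ members satisfy $f(v)=y$. Then there are random probability measures $G_y\le5M\varpi$ on $\mathcal A$ such that*
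$$\sum_{f\in\mathcal F}\Big\|\operatorname{law}\big((W_{f(v)})_{v\in V}\big)-\mathbb E\bigotimes_{v\in V}G_{f(v)}\Big\|\ll_s|Y|\,\Delta^{1-1/(3s)}\log M .$$

*Proof.* Put $\rho:=\Delta^{-1/s}$ and $J:=\lceil\rho^{-2/3}\rceil$. We may assume $J\rho\le1/2$. Otherwise $\Delta$ is bounded, and $G_y=\varpi$ will do.

For $S\subset Y$, write $W_S:=(W_y)_{y\in S}$ and
$$h_y(S):=\mathbb E\,\mathsf D\big(\operatorname{law}(W_y\mid W_{S\smallsetminus\{y\}})\,\big\|\,\varpi\big).$$
This is non-negative and non-decreasing in $S$, its increments being conditional mutual informations.

Let $\xi_y$ be independent uniform variables on $[0,1]$, independent of the $W_y$. Set $S_t:=\{y:\xi_y<t\}$ and $F(t):=\sum_y\mathbb E\,h_y(S_t)$. The chain rule, applied in the order of increasing $\xi_y$, and (8) give
$$\int_0^1F(t)\,\mathrm dt=\mathsf D\big(\operatorname{law}(W_Y)\,\|\,\varpi^{\otimes Y}\big)\le|Y|\log M .$$
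Thus $F(1/2)\le2|Y|\log M$. Consequently there is a $t\in\{0,\rho,\dots,(J-1)\rho\}$ with
$$F(t+\rho)-F(t)\le2|Y|\rho^{2/3}\log M .$$
Note that $t\le\rho^{1/3}$.

Let $S:=S_t$. Let $S'$ be a further random subset of $Y$, containing each point with probability $\rho$, independently of everything else. The random set $S\cup S'$ has density at most $t+\rho$. So the quantities $\Gamma_y:=h_y(S\cup S')-h_y(S)$ satisfy
$$\sum_y\mathbb E\,\Gamma_y\le2|Y|\rho^{2/3}\log M .$$

We first show that, given $W_S$, the variables attached to a typical $f$ are nearly independent. Fix $v\in V$, and put
$$f^*:=f(V\smallsetminus\{v\}),\qquad \iota_v(f):=h_{f(v)}(S\cup f^*)-h_{f(v)}(S).$$
Let $Z_y$ count the $f\in\mathcal F$ with $f(v)=y$ and $f^*\subset S'$. Among the $f$ with $f(v)=y$, each set $f^*$ meets at most $s^2$ of the sets of the same kind. Hence
$$\mathbb EZ_y^2\le\Delta^2\rho^{2s-2}+s^2\Delta\rho^{s-1}\ll\Delta^2\rho^{2s-2}.$$
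If $f^*\subset S'$, then $\iota_v(f)\le\Gamma_{f(v)}$. This event has probability $\rho^{s-1}$ and is independent of $S$. By the Cauchy–Schwarz inequality,
$$\sum_f\mathbb E\sqrt{\iota_v(f)}\le\rho^{1-s}\sum_y\mathbb E\big(Z_y\sqrt{\Gamma_y}\big)\ll|Y|\Delta\rho^{1/3}\sqrt{\log M}.\tag9$$

Now fix $S$, and let $G'_y:=\operatorname{law}(W_y\mid W_S)$ for $y\notin S$. Suppose $f(V)\cap S=\varnothing$. By the chain rule, the conditional law of $(W_{f(v)})_v$ given $W_S$ has mean relative entropy at most $\sum_v\iota_v(f)$ with respect to $\bigotimes_vG'_{f(v)}$. Pinsker's inequality then gives
$$\mathbb E\,\Big\|\operatorname{law}\big((W_{f(v)})_v\mid W_S\big)-\bigotimes_vG'_{f(v)}\Big\|\le\sum_v\sqrt{2\iota_v(f)}.\tag{10}$$

It remains to truncate the $G'_y$. Put
$$\mathcal A_y:=\{k:G'_y(k)>4M\varpi(k)\},\qquad\alpha_y:=G'_y(\mathcal A_y)\ge4M\varpi(\mathcal A_y).$$
These are functions of $W_S$. Summing over the values of $W_S$, expanding the numerator and applying (8), we find
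$$\mathbb E\prod_{y\notin S}\frac{1+\mathbf 1_{W_y\in\mathcal A_y}}{1+M\varpi(\mathcal A_y)}\le M^{|S|}.$$
By Jensen's inequality, it follows that
$$\big(\log2-\tfrac14\big)\sum_{y\notin S}\mathbb E\,\alpha_y\le|S|\log M .\tag{11}$$

Define $G_y:=\mathbf 1_{\mathcal A\smallsetminus\mathcal A_y}G'_y+\alpha_y\varpi$ for $y\notin S$, and $G_y:=\varpi$ for $y\in S$. Then $G_y\le5M\varpi$, and $\|G_y-G'_y\|\le2\alpha_y$ for $y\notin S$.

Each $y$ lies in at most $s\Delta$ of the sets $f(V)$, and $\mathbb E|S|\le\rho^{1/3}|Y|$. So the $f$ meeting $S$ contribute $O(|Y|\Delta\rho^{1/3})$ on average. By (11), replacing $G'_y$ with $G_y$ costs $O(|Y|\Delta\rho^{1/3}\log M)$. Averaging over $S$ and using (9) and (10), we obtain the lemma. □

We now verify (8) for the integers of a random block. Let $\mathcal A_0$ be the set of integers $k$ with $|k-\lambda|\le2\lambda^{2/3}$. We shall use repeatedly the elementary estimate
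$$\frac{\mathrm e^{-\lambda'}\lambda'^{\,k+h}}{(k+h)!}\asymp\pi(k)\qquad\big(k\in\mathcal A_0,\ |h|\le\lambda^{1/3},\ |\lambda'-\lambda|\le\lambda^{1/3}\big).\tag{12}$$
Let $\mathcal A:=\mathcal A_0\cup\{*\}$. Put $\varpi(k):=\pi(k)/2$ on $\mathcal A_0$, and give the remaining mass, which is at least $1/2$, to $*$.

**Lemma 5.** *Let $H$ be a sufficiently large integer, and suppose $P^+(H)\le2P\le H\le\exp(\lambda^{1/4})$. Let $I\in[x^{3/4},x]$ be an integer, let $i$ be a uniform random integer in $[I,2I)$, and put*
$$w_y:=\omega(iH+y,2P)\qquad(1\le y\le2H).$$
*Then there are $\mathcal A$-valued variables $W_y\in\{w_y,*\}$ that satisfy (8) with $M\ll\log H$, and are such that $\mathbb P(w_y\in\mathcal A_0,\ W_y=*)\ll1/H$.*

*Proof.* Put $z:=x^{1/H^2}$ and $b:=\lceil24\log H\rceil$. Let $\mathcal J$ be the set of primes in $(4H,z]$, and let $g_y$ be the product of those dividing $iH+y$. The $g_y$ are pairwise coprime. We set $W_y:=w_y$ if all three of the following conditions hold, and $W_y:=*$ otherwise:

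- $w_y\in\mathcal A_0$;
- $g_1\cdots g_{2H}\le x^{1/4}$;
- $w_y-\omega(g_y)\le9b$.

The mean of $\log(g_1\cdots g_{2H})$ is $O(H\log z)$. So the second condition fails with probability $O(1/H)$.

Since $iH+y\le x^2$, this integer has at most $8b$ prime factors exceeding $x^{1/(4b)}$. The primes $p\le x$ outside $\mathcal J$ have reciprocal sum at most $3\log H$. So the third condition fails with probability at most $2(3\log H)^b/b!\ll1/H$.

Since $\varpi(*)\ge1/2$, it suffices to prove (8) when $S\neq\varnothing$ and all $k_y\in\mathcal A_0$. Put $\lambda':=\sum_{p\in\mathcal J}1/p=\lambda+O(\log H)$. Prescribe values of the $g_y$ $(y\in S)$, with product $g\le x^{1/4}$. As $I/g\ge\sqrt x\ge z^{2c_0H}$, (S) shows that these values occur with probability at most
$$\frac2g\prod_{p\in\mathcal J,\ p\nmid g}\Big(1-\frac{|S|}p\Big)\le2\,\mathrm e^{-|S|\lambda'}\prod_{p\mid g}\frac1{p-2H}.$$
Moreover $\sum_{p\in\mathcal J}1/(p-2H)\le\lambda'+1$. The probability in (8) is therefore at most
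$$2\prod_{y\in S}\ \sum_{k_y-9b\le j\le k_y}\frac{\mathrm e^{-\lambda'}(\lambda'+1)^j}{j!}.$$
By (12), each inner sum is $O(b\,\pi(k_y))$, with an absolute constant. □

We can now finish the proof of Theorem 1. In view of (7), we may assume
$$\Lambda_0\le\Lambda\le\lambda^{1/(1000s^2)},$$
where $\Lambda_0$ is a large constant depending on $R$ and the $Q_j$.

Discard the vectors of $\mathcal K$ having a coordinate with $|k_j-\lambda|>\lambda^{2/3}$. Their measure is $O(\exp(-\lambda^{1/3}/3))$, which is less than $\sigma/2$. We keep the values of $\sigma$ and $\Lambda$, and apply Lemma 3 to the reduced set. Its two upper bounds then hold up to constant factors.

Set
$$P:=\min\big\{\mathrm e^{\sqrt{\Lambda\log\Lambda}},\ \lambda^{1/10}\big\},\qquad\nu:=\Big\lceil\frac{10sC_0\Lambda}{\log P}\Big\rceil,\qquad\Xi:=P\Lambda^{2\nu}.$$
If $\Lambda_0$ is large, then $\nu$ is large, $P\ge\Lambda^{100s^2}$, $P>P_1$, and $16\nu\log P\le\Lambda^2$. Each of $\mathrm e^{C_0\Lambda}$, $P^3$ and $\Xi^{3s}$ is at most $P^{\nu/(10s)}$, whence
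$$\mathrm e^{C_0\Lambda}P^{3-\nu/(3s)}\le\Xi^{-3s}.\tag{13}$$
Also $\log\Xi\ll_{r,R}\sqrt{\Lambda\log\Lambda}+\Lambda\log\Lambda/\log\lambda$. It therefore suffices to prove
$$N(x;\mathcal K)\gg x\sigma\,\Xi^{-2s}.\tag{14}$$

Let $\mathcal P$ be the set of primes in $(P,2P]$ and $t:=|\mathcal P|$. We have $P/(2\log P)\le t\le P$ and $s\nu\le t/4$. The products of $\lfloor t/2\rfloor$ distinct primes of $\mathcal P$ occupy at most $t$ dyadic intervals. So some interval $(D,2D]$ contains a set $\mathcal D$ of them with $|\mathcal D|\ge2^t/(t+1)^2$.

For $d\in\mathcal D$, let $\mathcal T_d$ be the set of $T\in\mathcal T$ such that each $T+\beta_v$ has exactly $\nu$ prime factors in $(P_1,2P]$, all belonging to $\mathcal P$ and none dividing $d$. This is a union of classes modulo
$$q:=q_1\prod_{P_1<p\le2P}p .$$
There are at least $(t/(4\nu))^{s\nu}$ ways to choose the $s$ disjoint sets of prime factors. Hence $\mathcal T_d$ has density
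$$\gg(\log P)^{-s}\Big(\frac t{8\nu P}\Big)^{s\nu}\ge(\log P)^{-s}\Lambda^{-2s\nu}.\tag{15}$$

Put $H:=q^2$, so that $P^\nu\le H\le \mathrm e^{O(P)}$. Let $\mathcal F$ consist of the maps
$$f(v)=d(T_0+\beta_v)\qquad(d\in\mathcal D,\ T_0\in\mathcal T_d,\ 1\le T_0\le H/d),$$
and let $Y\subset[1,2H]$ be the union of their images. The values of $f$ at two given points determine $d$ and $T_0$.

Every $y\in Y$ has exactly $\lfloor t/2\rfloor+\nu$ prime factors in $\mathcal P$. So the equation $f(v)=y$ leaves at most $\Delta:=P^\nu$ choices for $d$, and hence for $f$. The product of these prime factors exceeds $DP^\nu$, so $|Y|\le2^{t+1}H/(DP^\nu)$. With $\Theta:=\sum_{d\in\mathcal D}H/d$, we thus have
$$|\mathcal F|\le\Theta,\qquad|Y|\Delta\ll P^2\Theta .\tag{16}$$

Apply Lemma 5 with $I:=\lfloor xD/(4H)\rfloor$. Then apply Lemma 4 to $(W_y)_{y\in Y}$, with $M\ll P$. For a function $\psi$ of vectors indexed by $V$, define the true average and the model average by
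$$\mathcal S(\psi):=\frac1\Theta\sum_{f\in\mathcal F}\mathbb E\,\psi\big((w_{f(v)})_v\big),\qquad \mathcal S^*(\psi):=\frac1\Theta\sum_{f\in\mathcal F}\mathbb E\int\psi\ \mathrm d\bigotimes_vG_{f(v)} .$$

We have $iH+f(v)=d(T+\beta_v)$ with $T:=iH/d+T_0$. Put $X_d:=IH/d\in[x/9,x/4]$. Since $q\mid H/d$, the number $T$ runs exactly once over $\mathcal T_d\cap(X_d,2X_d]$ as $i$ and $T_0$ vary. Multiplication by $d$ does not change $\omega(\cdot,2P)$. Therefore $\mathcal S(\psi)$ is a convex combination of the averages
$$\frac1{X_d}\sum_{T\in\mathcal T_d\cap(X_d,2X_d]}\psi\big((\omega(T+\beta_v,2P))_v\big)\qquad(d\in\mathcal D).\tag{17}$$

Put $\zeta_v:=\gamma_v-\vartheta_v-\nu$. On $\mathcal T_d$, we have
$$\omega(T+\beta_v,2P)-\zeta_v=\omega(T+\beta_v)-\gamma_v .$$
We use the test functions
$$\psi_0(\mathbf w):=\frac1{\Pi(\mathbf w)}\sum_{\mathbf c\in\{0,\dots,B\}^V}\mu(\mathbf w-\boldsymbol\zeta-\mathbf c),$$
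$$\psi_u(\mathbf w):=\frac1\sigma\,\mathbf 1_{\mathcal K}\Big(\big(w_{u(j)}-\zeta_{u(j)}-\varepsilon_j(u)\big)_j\Big)\qquad(u\in U).$$
Note that $|\zeta_v|+B\ll\Lambda=o(\lambda^{1/3})$. So each test function vanishes unless the coordinates on which it depends lie in $\mathcal A_0$. We give it the value 0 when one of those coordinates is $*$.

By Lemma 3 and (12), all the test functions are $O(\mathrm e^{C_0\Lambda})$. For each of them, Lemmas 4 and 5, with (16) and (13), give
$$|\mathcal S(\psi)-\mathcal S^*(\psi)|\ll \mathrm e^{C_0\Lambda}\Big(\frac1H+P^{2-\nu/(3s)}\log P\Big)\ll\Xi^{-3s}.\tag{18}$$

Three inequalities remain to be checked. First, fix $\boldsymbol\kappa$ in the support of $\mu$. Apply Lemma 1, with $2P$ in place of $P$ and $k_v=\kappa_v+\zeta_v$, to each class modulo $q$ in $\mathcal T_d$. By (15) and (12), this $\boldsymbol\kappa$ contributes
$$\gg\mu(\boldsymbol\kappa)(\log P)^{-(3R+1)s}\Lambda^{-2s\nu}$$
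to the average (17) of $\psi_0$. Since $\mu$ has mass at least $1/2$, we obtain
$$\mathcal S(\psi_0)\gg\Xi^{-s}.\tag{19}$$

Second, by Lemma 2(a), if $T$ contributes to the average (17) of $\psi_u$, then $n_u(T)$ is counted by $N(x;\mathcal K)$. As $n_u$ is injective,
$$\mathcal S(\psi_u)\ll\frac{N(x;\mathcal K)}{\sigma x}.\tag{20}$$

Third, fix $f\in\mathcal F$ and a realization of the $G_y$. Write $G_{f(v)}(k)=g_v(k)\pi(k)$ for $k\in\mathcal A_0$, so that $0\le g_v\ll P$. Then
$$\int\psi_0\ \mathrm d\bigotimes_vG_{f(v)}=\sum_{\mathbf c}\sum_{\boldsymbol\kappa}\mu(\boldsymbol\kappa)\prod_{v\in V}g_v(\kappa_v+\zeta_v+c_v).$$
For each of the boundedly many $\mathbf c$, choose $u$ as in Lemma 2(b). Keep the $r$ factors indexed by $u(1),\dots,u(r)$, and bound each of the others by $O(P)$. By Lemma 3 and (12), the right-hand side is
$$\ll\frac{P^s}\sigma\sum_{u\in U}\sum_{\mathbf k\in\mathcal K}\Pi(\mathbf k)\prod_{j\le r}g_{u(j)}\big(k_j+\zeta_{u(j)}+\varepsilon_j(u)\big)\ll P^s\sum_{u\in U}\int\psi_u\ \mathrm d\bigotimes_vG_{f(v)} .$$
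Averaging, we get
$$\mathcal S^*(\psi_0)\ll\Xi^s\sum_{u\in U}\mathcal S^*(\psi_u).\tag{21}$$

Combining (18)–(21), we find
$$\Xi^{-s}\ll\Xi^s\,\frac{N(x;\mathcal K)}{\sigma x}+\Xi^{-2s}.$$
The implied constant does not depend on $\Lambda_0$. So the last term is absorbed by the left-hand side once $\Lambda_0$ is large enough. This proves (14), and with it Theorem 1. □
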